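# Finiteness of premodular pairs $(D,m)$ with $m\neq D$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $B_D$ be the indefinite rational quaternion division algebra of discriminant $D$, and let $m>1$ be squarefree. Following Bruin, Flynn, González and Rotger [BFGR], call $(D,m)$ *premodular* if some abelian surface $A/\mathbb Q$ has
$$\operatorname{End}^0_{\mathbb Q}A\simeq\mathbb Q(\sqrt m),\qquad \operatorname{End}^0_{\overline{\mathbb Q}}A\simeq B_D .$$
They conjecture that there are only finitely many premodular pairs, a case of Coleman's conjecture. Such a pair gives a non-CM rational point on the Atkin–Lehner quotient $X_D/w_m$ of the Shimura curve $X_D$ [BFGR, Thm 3.2].

**Known results.**

* The main theorem of [BFGR] (Thm 1.4), which uses [RSY], shows that $D=m$ or $D=pm$ with $p$ prime. It excludes certain congruence families and a finite list of pairs. It exhibits seven premodular pairs with $m\ne D$: $(6,2)$, $(6,3)$, $(10,5)$, $(14,7)$, $(22,2)$, $(22,11)$, $(58,29)$.
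* Rotger [Ro] shows, for maximal endomorphism rings, that $p=2$ or $p\equiv3\pmod 4$. He also obtains further quadratic residue conditions.
* Parent and Yafaev [PY] introduced a rank zero method for these curves. With it, Gillibert [Gi] proves that $X_{pq}/w_q$ has no non-CM rational point for primes $q>245$, $q\equiv3$, $p\equiv1\pmod4$, with $p$ large in terms of $q$.
* The preprint [St] concerns the other case, $m=D$.

These results leave infinitely many pairs with $m\neq D$ undecided, even for $p=2$. Suppose $p$ ramifies in an imaginary quadratic field of class number one, and $m$ is a product of an odd number of inert primes. Then $X_{pm}/w_m$ has a rational CM point [GR, §5], so one cannot exclude $(pm,m)$ by showing that the curve has no rational points.

**New results.** We prove the conjecture for $m\ne D$.

**Theorem A.** *There are only finitely many premodular pairs $(D,m)$ with $m\ne D$. For each of them, the prime $p=D/m$ satisfies $p<887$, unless $m=2$ or $m$ is a prime $\equiv1\pmod 4$.*

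So, outside a finite set of pairs, the geometric endomorphism algebra is $B_m$. Each $m$ occurs with only finitely many $D$. Only finitely many $m$ with an odd number of prime factors occur at all.

**Theorem B.** *Fix a prime $p\not\equiv1\pmod4$. For all but finitely many discriminants $D=pm$, every rational point of $X_D/w_m$ is a CM point.*

We do not list the exceptional pairs, and the finiteness proof is not effective. The case $m=D$ of the conjecture remains open.

**Method.** Section 2 bounds $p$ for $m>2$ using isogeny characters, in the manner of [Ma], [Jo], [Mo] and [Ro]. The rest starts from Mazur's rank zero method, used with Gross vectors as in [PY]: a rational point forces certain $p$-adic integrals to vanish. We express these integrals as supersingular residues of products of theta series. The new step is that vanishing residues at infinitely many levels force vanishing at one *fixed* level, for a whole family of rotated integrands. This is impossible by Weierstrass preparation.

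## 2. Bounding $p$ when $m>2$

**Proposition 2.1.** *Let $(pm,m)$ be premodular with $p$ odd. Then $p\equiv3\pmod4$. If $m>2$ and $p\ge887$, then $m$ is a prime $\equiv1\pmod4$ and $pm$ is bounded by an absolute constant.*

*Proof.* Put $F=\mathbb Q(\sqrt m)$ and $B=B_{pm}$. We use the following standard facts ([Ro, §§1–2], [ST]).

The endomorphisms of $A$ are defined over an imaginary quadratic field $K=\mathbb Q(\sqrt{-\delta})$, and $B\simeq(-\delta,m)_{\mathbb Q}$. Write $B=F\oplus F\pi$, with $\pi$ anticommuting with $\sqrt m$. Galois acts on $\pi$ through the quadratic character $\chi_K$. Each $V_rA$ has rank two over $F\otimes\mathbb Q_r$, with cyclotomic determinant. We write $\chi_r$ for the cyclotomic character mod $r$.

The surface $A$ has potentially good reduction everywhere. Let $\sigma$ be an inertia element ($i=0$) or a Frobenius element ($i=1$) at a prime $\ell$. Its trace $a(\sigma)$ on $V_rA$ lies in $\mathcal O_F$, is independent of $r\neq\ell$, and satisfies $a(\sigma)^2\le4\ell^i$. Conjugating by $\pi$ gives
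$$a(\sigma)\in\mathbb Z\ \text{ if }\sigma\in G_K,\qquad a(\sigma)\in\mathbb Z\sqrt m\ \text{ otherwise}.\tag{1}$$

*Step 1: the character at $p$ (compare [Ro, §3]).* The prime $p$ is inert in $F$, so we may scale $\pi$ to be a uniformizer of $B_p$. Take a Galois-stable lattice $M\subset V_pA$ that is a module over the maximal order of $B_p$. Galois acts on $M/\pi M$ by a character $\alpha:G_{\mathbb Q}\to\mathbb F_{p^2}^\times$, and on $\pi M/pM$ by $\chi_K\alpha^p$. Hence $\chi_K\alpha^{p+1}=\chi_p$, and $\psi=\alpha^2\chi_p^{-1}$ satisfies $\psi^{p+1}=1$.

On inertia at $p$, $\alpha$ is a power of $\chi_p$ by Kronecker–Weber, so $\psi$ is an odd power of $\chi_p$. Its order there divides $\gcd(p-1,p+1)=2$. So that order is exactly $2$, and $p\equiv3\pmod4$.

Assume from now on that $m>2$ and $p\geq887$. By (1), inertia elements have $a^2\in\{0,1,3,4\}$, so their eigenvalues are twelfth roots of unity. Thus $\psi^6$ is everywhere unramified, and $\psi^6=1$. Since $4\mid p+1$, the character $\chi_K=\chi_p\alpha^{-p-1}$ has order dividing $3$ on inertia away from $p$. Hence $K=\mathbb Q(\sqrt{-p})$.

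For a Frobenius element at $\ell\ne p$ we have $a^2\equiv\ell(\psi+2+\psi^{-1})\pmod p$. Therefore
$$a^2\in\{0,\ell,3\ell,4\ell\}\qquad\text{if }\ell<p/4.\tag{2}$$

*Step 2: the character at $q$.* Let $q$ be an odd prime dividing $m$. It is inert in $K$, because $(-p,m)_{\mathbb Q}$ ramifies at $q$. The group $G_K$ acts on $V_qA$ through the units of the maximal order of $B_q^{\rm op}$. Reduction gives $\alpha_q:G_K\to\mathbb F_{q^2}^\times$ with $\alpha_q^{1+q}=\chi_q$. Put $\psi_q=\alpha_q^{1-q}=\alpha_q^2\chi_q^{-1}$. We claim that $\theta=\psi_q^6$ is trivial.

The character $\theta$ is unramified outside $q$. At split primes we have $a^2\equiv\ell(\psi_q+2+\psi_q^{-1})\pmod q$. So by (2), $\theta$ is trivial at all split primes of norm less than $p/4$.

By class field theory there is an integer $c$ such that $\theta((x))=(x/\bar x)^c\bmod q$ for all $x$ prime to $q$. We may take $|c|\le7$. For $q\le13$, reduce $c$ modulo $q+1$. For $q>13$, the surface has good reduction over the degree $12$ extension of $K_q^{\rm nr}$. By Raynaud [Ra, §3.4], on inertia we then have $\alpha_q^{12}=\omega^{s+qs'}$ with $0\le s,s'\le12$, where $\omega$ is a fundamental character of level two. Taking norms gives $s+s'\equiv12\pmod{q-1}$. So $s+s'=12$, and $c=\pm(s-6)$ works.

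Since $p>163$, the class number of $K$ exceeds one. So there is a split prime $\ell_0\le\sqrt{p/3}$. We have $49\ell_0^2<(\ell_0-1)p$: use $p\ge887$ if $\ell_0\le17$, and $p\ge3\ell_0^2$ otherwise. Choose $u_0$ with $|u_0|\le\ell_0$ and $u_0^2\equiv-p\pmod{4\ell_0}$, and put
$$x_i=\tfrac12\left(u_0+2\ell_0i+\sqrt{-p}\right),\qquad -3\le i\le3 .$$
The norm of $x_i$ is $\ell_0$ times an integer less than $p/4$, and no rational prime divides $x_i$. So $(x_i)$ is a product of split primes of norm less than $p/4$, and $\theta((x_i))=1$.

Together with $1$, the ratios $x_i/\bar x_i$ give $\min(q,7)+1$ distinct solutions of $y^c=1$ in $\mu_{q+1}$. Either these exhaust $\mu_{q+1}$, or $c=0$. In both cases $\theta$ factors through the class group. That group is generated by split primes of norm at most $\sqrt{p/3}$, so $\theta=1$.

*Step 3.* On inertia at $q$ write $\alpha_q=\omega^b$. Then $b\equiv1\pmod{q-1}$, so $b$ is odd. Since $\theta=1$, we have $q+1\mid6b$. Hence $q\equiv1\pmod4$.

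No element of the division algebra $B_q$ can now have reduced characteristic polynomial $x^2+1$. So inertia elements at $\ell\nmid pq$ have $a\in\{\pm1,\pm2\}$, and the quadratic character $\psi^3$ is unramified outside $pq$.

We show that $\psi^3(\ell)=-1$ for every prime $\ell\nmid pq$ with $\ell<\max(p,q)/4$.

* If $\ell$ splits in $K$, the conclusion of (2) holds, by the congruence modulo $p$ or modulo $q$. As $a\in\mathbb Z$, we get $a^2/\ell\in\{0,3\}$.
* If $\ell$ is inert, then $q\mid a^2$. So $a=0$, either by (2) or because $a^2\le4\ell<q$.

In both cases $\psi+\psi^{-1}\in\{-2,1\}$ at $\ell$, so $\psi^3(\ell)=-1$.

Taking $\ell=\ell_0$ shows that $\psi^3\neq\chi_K$. So $\psi^3$ has conductor exactly $pq$. Thus $q$ is the only odd prime factor of $m$. Since $m$ has an odd number of prime factors, $m=q$.

Finally, a quadratic character of sufficiently large modulus $N$ takes the value $1$ at some prime $\ell\le N^{1/3}$ [Po, Thm 1.3]. This bounds $pq$. ∎

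## 3. Rational points and $p$-adic measures

### 3.1. Uniformization

Let $D=pm$. Let $H$ be the definite quaternion algebra of discriminant $m$, and let $R\subset H$ be a maximal $\mathbb Z[1/p]$-order. All right ideals of $R$ are principal.

Let $\Gamma$ be the image of $R^\times$ in $H^\times/\mathbb Q^\times$. Let $\tilde\Gamma$ be generated by $\Gamma$ and the elements of $R$ of reduced norm $m$. Call an element *even* or *odd* according to the parity of $v_p(\operatorname{nrd})$, and let $\Gamma_+\subset\Gamma$ be the even subgroup. The reduced norm identifies $\tilde\Gamma/\Gamma_+$ with the square classes $\{1,p,m,pm\}$. These groups act on the $p$-adic upper half plane $\mathcal H_p$ and on its tree.

We use the Čerednik–Drinfeld theorem in the following form ([BC], [JL]). There is a Hecke-equivariant identification $X_D(\overline{\mathbb Q}_p)=\Gamma_+\backslash\mathcal H_p(\overline{\mathbb Q}_p)$, under which the classes $p$ and $m$ act as $w_p$ and $w_m$. Moreover $\sigma[z]=w_p^{\epsilon(\sigma)}[\sigma z]$, where $\epsilon:G_{\mathbb Q_p}\to\mathbb Z/2$ is the nontrivial unramified character. Points fixed by nonscalar elements of $H$ are CM points.

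The next lemma is a variant of the local analysis in [RSY].

**Lemma 3.1.** *Let $p\not\equiv1\pmod4$, and let $[z]$ be a non-CM point with rational image on $X_D/w_m$. Then $[\mathbb Q_p(z):\mathbb Q_p]\le48$, and $z$ reduces to the midpoint of an edge $e$. There are $w,j\in R$ with the following properties.*

1. *$w$ reverses $e$. Either $w^2=-p$, or $p=2$ and $w=1+\sqrt{-1}$.*
2. *$j$ fixes $e$, $j^2=-m$, and $ja=\bar aj$ for all $a\in k:=\mathbb Q(w)$.*
3. *Let $O$ be the ring of integers of $k$. Either $R=R^{(1)}:=O[1/p]\oplus O[1/p]j$, or $pm$ is odd and $R=R^{(2)}:=\mathbb Z[1/p]\langle w,\frac{1+u}2\rangle$. Here $u\in\{j,wj\}$ is chosen with $u^2\equiv1\pmod4$.*

*Proof.* For $\sigma\in G_{\mathbb Q_p}$ there is a unique $g_\sigma\in\tilde\Gamma$ with $\sigma z=g_\sigma z$, and it has parity $\epsilon(\sigma)$. So $\mathbb Q_p(z)$ is Galois over $\mathbb Q_p$, and its group embeds in the stabilizer $S\subset\tilde\Gamma$ of the reduction of $z$.

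As $S$ contains an odd element, this reduction is the midpoint of an edge $e$. The ramification index of $\mathbb Q_p(z)$ is therefore even, so $S$ contains an even involution. The group $S_0=S\cap\Gamma_+$ is the unit group of an Eichler order modulo $\pm1$. Hence $|S|\le4|S_0|\le48$.

Let $p\equiv3\pmod4$. An involution in $S_0$ would give a square root of $-1$ that is triangular modulo $p$, which is impossible. So $|S_0|$ is odd, and a Sylow $2$-subgroup of $S$ maps isomorphically onto $\tilde\Gamma/\Gamma_+$. Its elements of classes $p$ and $m$ lift to $w,j\in R$ with $w^2=-p$ and $j^2=-m$. They commute up to sign and generate different fields, so they anticommute. The same argument applies if $p=2$ and $S_0=1$.

Let $p=2$ and $S_0\neq1$. The Iwahori subgroup is a pro-$2$ group, so some $i\in R$ with $i^2=-1$ fixes $e$. It fixes no other edge, and $w=1+i$ reverses $e$. Decomposing under conjugation by $i$ gives $R=O[1/2]\oplus O[1/2]j$, with $j$ anticommuting with $i$. Comparing discriminants and scaling $j$ by a power of $w$ gives $j^2=-m$. As $j$ is even and normalizes $k$, it fixes $e$.

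For (3), note that $\mathbb Z[1/p]\langle w,j\rangle$ is maximal at all odd primes. So $R=R^{(1)}$ if $pm$ is even. If $pm$ is odd, one of $j,wj$ has square $\equiv3\pmod4$. It generates the integers of a ramified extension of $\mathbb Q_2$, so it lies in exactly two maximal orders of $H_2$. These are the completions of the distinct maximal orders $R^{(1)}$ and $R^{(2)}$. ∎

### 3.2. Measures

For oriented edges $e_1,e_2$ and $p\nmid r$, put
$$B_r(e_1,e_2)=\#\{\beta\in R/p^{\mathbb Z}:\operatorname{nrd}\beta\in rp^{\mathbb Z},\ \beta e_1=e_2\}.$$
Eichler's theory of Brandt matrices gives
$$B_r(e_1,e_2)=\sum_\varphi a_r(\varphi)\varphi(e_1)\varphi(e_2).\tag{3}$$
Here $\varphi$ runs over a suitably normalized eigenbasis of the $\Gamma$-invariant functions on oriented edges. The values are algebraic, and we embed them in $\mathbb C_p$.

A function is *new* if its sums over the edges with a given source, and with a given target, vanish. For new $\varphi$, the $a_r(\varphi)$ are the coefficients of a newform $f_\varphi$ of level $pm$, and distinct $\varphi$ give distinct newforms. For the other $\varphi$, they are the coefficients of a form in $M_2(\Gamma_0(m))$.

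Call $\varphi$ *symmetric* if it is invariant under reversal of edges. A symmetric new function defines a bounded measure $\mu_\varphi$ of total mass zero on $\mathbb P^1(\mathbb Q_p)$. The set of ends beyond an edge $e'$ has measure $\pm\varphi(e')$, with sign given by the parity of the source of $e'$. Odd elements of $\Gamma$ negate $\mu_\varphi$. If $\varphi\neq0$, then
$$\Big(\int\frac{d\mu_\varphi(x)}{z-x}\Big)dz\tag{4}$$
is the pullback of a nonzero holomorphic differential on $X_D$ (see [Da, §2]).

We use Waldspurger's theorem [Wa] in this form: if a vector in the automorphic representation of a new eigenfunction $\varphi$ has nonzero period over the torus of a quadratic subfield of $H$, then $L(f_\varphi,1)\ne0$.

**Lemma 3.2.** *Let $h$ be a rational function whose zeros and poles lie in $\mathcal H_p$ and reduce to a single point of the tree. Suppose that $\operatorname{div}h$ maps to a $\mathbb Q$-rational divisor on $X_D$. Then $\int\log h\,d\mu_\varphi=0$ for every symmetric new eigenfunction $\varphi$ with $L(f_\varphi,1)\neq0$.*

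*Proof.* In the Manin–Drinfeld uniformization of $J=\operatorname{Jac}X_D$, the divisor class is represented by the multiplicative integrals of $h$ [Da, §2]. These are units, because $|h|$ is constant on $\mathbb P^1(\mathbb Q_p)$. So the integral in question is the $f_\varphi$-component of the logarithm of a point of $J(\mathbb Q)$. The corresponding isogeny factor of $J$ has finitely many rational points, by Kolyvagin–Logachev and Kato [Kat, Cor. 14.3]. ∎

## 4. The case $m=2$

**Proposition 4.1.** *For all sufficiently large primes $p\equiv3\pmod4$, every rational point of $X_{2p}/w_2$ is a CM point.*

*Proof.* Suppose not, and take $z,e,w,j$ from Lemma 3.1. The maximal order at the source $v$ of $e$ is a Hurwitz order $\mathcal O$. We may choose standard quaternion units $i_1,i_2,i_3$ so that $j=i_1+i_2$.

Since $j$ fixes $e$, the field $\mathbb Q(j)$ embeds in $\mathbb Q_p$. Let $a+bi_3$, with $a,b\in\mathbb Q(j)$, act by $x\mapsto(ax+b)/(-\bar bx+\bar a)$. Choose the embedding so that $e$ points from $v$ towards $0$. Then $jx=-x$ and $wx=c/x$ with $v_p(c)=1$. The number $s=z^2/c$ is a unit, and $s\ne\pm1$ because $z$ is not CM.

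Put $\varphi_0=4B_5(e,\cdot)-3B_7(e,\cdot)$. This function is integer valued, and it is symmetric because $w$ reverses $e$. It is new, because $\Gamma$ is transitive on vertices and its sum over the edges leaving $v$ is $24(4\cdot6-3\cdot8)=0$. By (3), it is a combination of new eigenfunctions with $\varphi(e)\neq0$. As $\mathbb Z[j]$ has class number one, $\varphi(e)$ is a toric period. So Lemma 3.2 applies to $\mu=\mu_{\varphi_0}$ and
$$h(x)=\frac{x^2-cs}{x^2-c/s},\qquad\operatorname{div}h=(z)+(jz)-(wz)-(wjz).$$

Let $\beta=x_0+x_1i_1+x_2i_2+x_3i_3=a+bi_3\in\mathcal O$ have norm $r\in\{5,7\}$. Then
$$a=x_0+\tfrac{x_1+x_2}2j,\qquad b=x_3+\tfrac{x_1-x_2}2j .$$
Since $r$ is not a norm from $\mathbb Z[j]$, the integer $4N(b)$ lies in $[1,28]$. So for $p>28$, the point $\beta(0)=b/\bar a$ lies in $U=\mathbb P^1(\mathbb Q_p)\smallsetminus p\mathbb Z_p$. It follows that $\mu(U)=0$ and
$$\int_Ux^{-2}d\mu\equiv\pm(4M_5-3M_7)\pmod p,\qquad M_r=\sum_{\operatorname{nrd}\beta=r}\frac{\bar a^2}{b^2}=\sum_{\operatorname{nrd}\beta=r}\frac{\operatorname{Re}(a^2)\operatorname{Re}(b^2)}{N(b)^2}.$$
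The last equality comes from changing the signs of $x_0$ and $x_3$.

Only the terms with $4N(b)=17$ can fail to be $17$-integral. They have $(2x_3,x_1-x_2)=(\pm3,\pm2)$. They also have $(2x_0,x_1+x_2)=(\pm1,\pm1)$ if $r=5$, and $(\pm3,\pm1)$ if $r=7$. They contribute $-16/289$ to $M_5$ and $112/289$ to $M_7$. So $4M_5-3M_7$ is a fixed nonzero rational number, and $\int_Ux^{-2}d\mu$ is a unit for large $p$.

Now $w$ exchanges $U$ with its complement and negates $\mu$. Also $h(wx)=s^2/h(x)$. Hence
$$0=\int\log h\,d\mu=2\int_U\log h\,d\mu=-2\sum_{i\ge1}\frac{c^i(s^i-s^{-i})}{i}\int_Ux^{-2i}d\mu .$$
The term $i=1$ is nonzero and has strictly larger absolute value than all the others. This is a contradiction. ∎

## 5. The integrals as residues

From now on, fix $p\not\equiv1\pmod 4$, a field $k$ as in Lemma 3.1, and $d\in\{1,2\}$ prime to $p$. Let $\mathfrak p=wO$.

### 5.1. Theta series

For squarefree $m$ prime to $dp$ and locally constant $f:O_p^\times\to\mathbb C_p$, put
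$$\Phi_m(f)=\sum_{\mathfrak a}\ \sum_{\substack{a,b\in\mathfrak a\smallsetminus\mathfrak p\\ a\equiv b\ (d\mathfrak a)}}f(b/a)\,\mathsf q^{(Na+mNb)/(dN\mathfrak a)},\qquad \mathsf q=e^{2\pi i\tau}.$$
Here $\mathfrak a$ runs over integral ideals prime to $2p$ representing the ideal classes of $O$. This theta series has weight two on $\Gamma_0(mp^r)$ for some $r$. Splitting $a$ and $b$ into congruence classes gives a finite sum
$$\Phi_m(f)=\sum_iA_i(\tau)A'_i(m\tau).\tag{5}$$
The $A_i$ and $A_i'$ are weight one forms on $\Gamma(d)\cap\Gamma_1(p^r)$ that **do not depend on $m$**.

A weight two form $G$ on $\Gamma_0(mp^r)$ is a $p$-adic modular form in Katz's sense [Ka1, Ch. V]. So it defines a differential $G\,d\mathsf q/\mathsf q$ on the ordinary locus of the stack $X_0(m)$. Let $\operatorname{Res}G$ be the vector of its residues at the supersingular points. We use the following standard properties (see [Co]).

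* **(R1)** If $G$ has integral $\mathsf q$-expansion, then $\operatorname{Res}G$ is integral. Modulo $p^\nu$, it is computed from Laurent expansions in the universal deformation parameters.
* **(R2)** $U_p$ is the trace along the canonical lift of Frobenius. So it permutes the residues, and $\operatorname{Res}U_p^2G=\operatorname{Res}G$. Likewise, the trace from level $m\ell$ to level $m$ sums the residues over each fibre.
* **(R3)** $\operatorname{Res}$ kills $g(\tau)$ and $g(p\tau)$ for $g\in M_2(\Gamma_0(m))$. It is injective on the $p$-new subspace of $S_2(\Gamma_0(pm))$.

By (R1), $f\mapsto\operatorname{Res}\Phi_m(f)$ extends to continuous $f$, and in sup norms
$$\|\operatorname{Res}\Phi_m(f)\|\le\|f\|.\tag{6}$$

### 5.2. The residue formula

Call $m$ *admissible* if it is prime to $d$ and is a product of an odd number of distinct primes inert in $k$. Then $H=k\oplus kj$, with $j^2=-m$, has discriminant $m$. We take $R=R^{(d)}$. Every situation in Lemma 3.1 is of this form.

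Choose $\eta\in O_p^\times$ with $N\eta=-m$. Identify $H_p$ with $\operatorname{End}_{\mathbb Q_p}(k_p)$ by $(a+bj)v=av+b\eta\bar v$. Then $e$ is the edge joining the lattices $O_p$ and $\mathfrak pO_p$. The coordinate $t=v/\bar v$ identifies $\mathbb P^1(\mathbb Q_p)$ with the group
$$T=\{t\in k_p:Nt=1\}.$$
An element $a\in k^\times$ acts by $t\mapsto(a/\bar a)t$. The element $j$ acts by $t\mapsto\kappa/t$, where $\kappa=\eta/\bar\eta$. The character $\operatorname{sgn}(v/\bar v)=(-1)^{\operatorname{ord}_{\mathfrak p}v}$ of $T$ distinguishes the two sides of $e$.

The right $R$-ideal
$$\Lambda_{\mathfrak a}=d\mathfrak aR=\{a+bj:\ a,b\in\mathfrak a[1/p],\ a\equiv b\bmod d\mathfrak a[1/p]\}$$
has reduced norm $dN\mathfrak a$. For $d=2$, the second equality uses $w\equiv1\pmod{2O}$. Write $\Lambda_{\mathfrak a}=g_{\mathfrak a}R$, and define the Gross vector (compare [Gr])
$$\gamma=\sum_{\mathfrak a}g_{\mathfrak a}^{-1}e,$$
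a formal sum of oriented edges modulo $\Gamma$. Let $\mathcal G_m$ be the set of new eigenfunctions $\varphi$ with $\varphi(\gamma)\ne0$.

Since $w\Lambda_{\mathfrak a}=\Lambda_{\mathfrak a}$ and $\Lambda_{\mathfrak a}j=j\Lambda_{\bar{\mathfrak a}}$, the vector $\gamma$ is invariant under reversal and under $j$. Also $\varphi(\gamma)$ is a period over the torus of $k$. So for $\varphi\in\mathcal G_m$,
$$\varphi\text{ is symmetric},\qquad\mu_\varphi\text{ is }j\text{-invariant},\qquad L(f_\varphi,1)\ne0.\tag{7}$$

**Proposition 5.1.** *For admissible $m$ and continuous $f$,*
$$\operatorname{Res}\Phi_m(f)=\pm\sum_{\varphi\in\mathcal G_m}\varphi(\gamma)\Big(\int_Tf(-t/\eta)\operatorname{sgn}(t)\,d\mu_\varphi(t)\Big)\operatorname{Res}f_\varphi .$$
*In particular, by (R3), the left side vanishes if and only if all the integrals vanish.*

*Proof.* By (6) we may assume that $f$ is locally constant. Let $s$ be large and even, and put
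$$\Sigma_s=\{\alpha=a+bj:\ a,b\in O_p^\times,\ v_p(\operatorname{nrd}\alpha)=s\}.$$

A rank one operator $v\mapsto v_1\operatorname{Tr}(v_2v)$ has $a=v_1v_2$ and $|b|=|a|$. Its operator norm is $C|a|$, where $C$ depends only on $k_p$. Its kernel is the point $t=-b\eta/a$. By compactness, for large $s$ the set $\Sigma_s$ consists of all $\alpha$ of operator norm $C$ with $v_p(\operatorname{nrd}\alpha)=s$. Each of these is close to a rank one operator.

Let $I$ be the group of isometries of $k_p$. This is the Iwahori subgroup fixing $e$. By the previous paragraph, $\alpha\mapsto\alpha^{-1}e$ identifies $I\backslash\Sigma_s$ with the edges at one fixed distance $s+O(1)$ from $e$. Each is oriented so that its source has the same parity as the source of $e$.

The ends lying beyond such an edge $e'$, as seen from $e$, form a small disc $U_{e'}$. These discs partition $T$. For $t\in U_{e'}$ we have $f(b/a)=f(-t/\eta)$; call this value $f(e')$. The edges point outwards on one side of $e$ and inwards on the other. So for symmetric new $\varphi$,
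$$\varphi(e')=\pm\operatorname{sgn}(t)\mu_\varphi(U_{e'}),$$
with a sign independent of $e'$ and $\varphi$.

For $p\nmid r$, the $r$-th coefficient of $U_p^s\Phi_m(f)$ is, by (3),
$$\sum_{\mathfrak a,e'}f(e')B_r(e',g_{\mathfrak a}^{-1}e)=\sum_\varphi a_r(\varphi)c_\varphi,\qquad c_\varphi=\varphi(\gamma)\sum_{e'}f(e')\varphi(e').$$
For large $s$, the form $U_p^s\Phi_m(f)$ has level $pm$. Subtract $\sum_{\varphi\in\mathcal G_m}c_\varphi f_\varphi$ and a suitable form of level $m$. The remainder has only exponents divisible by $p$. By the Atkin–Lehner lemma it is $g(p\tau)$ with $g$ of level $m$. Now apply (R2) and (R3). ∎

## 6. Changing the level

**Lemma 6.1.** *Let $E,E'$ be supersingular elliptic curves over $\overline{\mathbb F}_p$, and let $M\ge1$. Let $\theta:E\to E'$ have degree prime to $dp$. For every sufficiently large $m\equiv\deg\theta\pmod{dp^M}$, the coset $\theta+dp^M\operatorname{Hom}(E,E')$ contains an isogeny of degree $m$.*

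*Proof.* This is a case of the classical representation theorem for positive quaternary forms. At a prime dividing $dp$, a local solution is $\theta u$, where $u\equiv1\pmod{dp^M}$ has reduced norm $m/\deg\theta$. By Hensel's lemma, the local density there is bounded below. At any other prime $\ell$, the degree form is the determinant on $M_2(\mathbb Z_\ell)$, with density at least $1-\ell^{-2}$.

By Siegel's formula, the Eisenstein part of the theta series of the coset has $m$-th coefficient $\gg m$. The cuspidal part contributes $O(m^{1/2+\varepsilon})$. ∎

**Proposition 6.2 (transfer).** *Let $f$ be continuous. Let $m_i\to\infty$ be squarefree integers prime to $dp$ that converge $p$-adically to $m_\infty$. Suppose that $\|\operatorname{Res}\Phi_{m_i}(f)\|\to0$. Then $\|\operatorname{Res}\Phi_{m_i'}(f)\|\to0$ for every sequence of squarefree positive integers $m'_i$ prime to $dp$ that converges $p$-adically to $m_\infty$.*

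*Proof.* Fix $\nu$. By (6) we may assume that $f$ is integral and locally constant, and work modulo $p^\nu$. We claim that there is an $M$ with the following property.

> Let $\phi,\phi':E\to E'$ be isogenies of supersingular curves, of squarefree degrees $m,m'$ prime to $dp$, with $\phi\equiv\phi'\pmod{dp^M}$. Then the residue of $\Phi_m(f)$ at $(E,\ker\phi)$ is congruent modulo $p^\nu$ to that of $\Phi_{m'}(f)$ at $(E,\ker\phi')$.

The claim implies the proposition. There are finitely many pairs $E,E'$ and finitely many cosets. So by Lemma 6.1, if $m'\equiv m_\infty\pmod{p^M}$ and $i$ is large, every residue of $\Phi_{m'}(f)$ is congruent to a residue of $\Phi_{m_i}(f)$.

To prove the claim, we may assume by linearity that $f$ is $\mathbb Z$-valued. Fix a level $d$ structure on $E$. Its images under $\phi$ and $\phi'$ agree. Let $\mathcal E$ be the universal deformation of $E$ over $\mathcal R=W(\overline{\mathbb F}_p)[[u]]/p^\nu$. For a fixed large $r\geq\nu$, let $\mathcal C$ be the coordinate ring of $\mathcal E[p^r]$. It is finite and free over $\mathcal R$. Define $\mathcal R',u',\mathcal C'$ in the same way for $E'$.

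Modulo $p^\nu$, the forms in (5) are functions of an ordinary curve with level $d$ structure and a generator of the étale quotient of its $p^r$-torsion. Extending by zero to non-generators, they give elements $A_i\in\mathcal C[1/u]$ and $A'_i\in\mathcal C'[1/u']$.

The isogeny $\phi$ lifts uniquely to an isogeny $\mathcal E\to\mathcal E_\phi$. This induces compatible isomorphisms $\phi^*:\mathcal R'\to\mathcal R$ and $\phi^*:\mathcal C'\to\mathcal C$. On the Tate curve, pushing these data forward by the quotient by $\mu_m$ is the substitution $\mathsf q\mapsto\mathsf q^m$. So the expansion of $\Phi_m(f)$ at $(E,\ker\phi)$ is
$$\sum_iA_i\,\phi^*A_i' .$$
Its differential is obtained by multiplying by a fixed element of $\mathcal C[1/u]\,du$, which comes from the Kodaira–Spencer map.

Given $s$, Drinfeld's rigidity lemma [Ka2, Lemma 1.1.3] provides an $M_0$ such that every element of $p^{M_0}\operatorname{Hom}(E,E')$ lifts to a map $\mathcal E\to\mathcal E_\phi$ over $\mathcal R/u^s$. Take $M=M_0+r$. Then $\phi'$ lifts to a map $\mathcal E\to\mathcal E_\phi$ over $\mathcal R/u^s$ that agrees with $\phi$ on $p^r$-torsion. Thus $\phi^*\equiv\phi'^*\pmod{u^s}$ on $\mathcal C'$.

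Also $\phi^*(u')^{-1}\in u^{-\nu}\mathcal R$ for every $\phi$. So the two expansions differ by an element of $u^{s-s_0}\mathcal C$, with $s_0$ independent of $s,\phi,\phi'$. For large $s$, the two differentials therefore have the same principal part. This proves the claim. ∎

For $\lambda\in O_p^\times$ put $f^\lambda(y)=f(y/\lambda)+f(y/\bar\lambda)$.

**Lemma 6.3.** *Let $\lambda\in O$ satisfy $\lambda\equiv1\pmod d$ and have prime norm $\ell\nmid dpm$. Then*
$$\|\operatorname{Res}\Phi_m(f^\lambda)\|\le\|\operatorname{Res}\Phi_{m\ell}(f)\|.$$

*Proof.* By (R2) and (6), it suffices to show that $\Phi_m(f^\lambda)$ is the trace of $\Phi_{m\ell}(f)$ when $f=\rho$ is a character of finite order.

In (5) we can then take $A'_i=\sum\rho(b)\mathsf q^{Nb/(dN\mathfrak a)}$, with $b$ running over the elements prime to $\mathfrak p$ in a class of $\mathfrak a/d\mathfrak a$. The nebentypus of this form at $\ell$ is $\rho(\ell)$. So the trace of $A_i'(\ell\tau)$ is $A_i'(\ell\tau)+\rho(\ell)^{-1}U_\ell A_i'$. Inclusion–exclusion gives
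$$U_\ell A_i'=(\rho(\lambda)+\rho(\bar\lambda))A_i'-\rho(\ell)A_i'(\ell\tau).$$
Hence the trace is $(\rho(\lambda)^{-1}+\rho(\bar\lambda)^{-1})A_i'$, as required. ∎

Let $2n$ be the number of roots of unity in $R\cap k$. Thus $n=2$ if $k=\mathbb Q(\sqrt{-1})$, $n=3$ if $(p,d)=(3,1)$, and $n=1$ otherwise.

**Lemma 6.4.** *There are an admissible $m_0$ and a $\varphi\in\mathcal G_{m_0}$ with $\int_Tt^n\,d\mu_\varphi\ne0$.*

*Proof for $p=2,3$.* Take $m_0=7$ if $p=2$, and $m_0=5$ if $p=3$. The curves $X_{14}$ and $X_{15}$ have genus one [BFGR, Table 1]. So the quotient of the tree by $\Gamma_+$ has first Betti number one.

Here $\gamma$ is a single edge, and $w_p$ reverses it. If it were a bridge, its two sides would be isomorphic and the Betti number would be even. So it lies on the cycle. The harmonic cocycle, unique up to scaling, is therefore nonzero on $\gamma$ and negated by $w_p$. This means that it comes from some $\varphi\in\mathcal G_{m_0}$.

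A nonzero holomorphic differential on a genus one curve has no zeros. The stabilizer of $t=0$ in $\Gamma_+$ has order $n$. So (4) vanishes there to order exactly $n-1$, which says that $\int t^{-n}d\mu_\varphi\neq0$. Now use $j$-invariance.

*Proof for $p\ge7$.* Let $\Theta_m$ be the series $\Phi_m(1)$ with the condition $a,b\notin\mathfrak p$ removed. It has level $pm$. For admissible $m$, its coefficients prime to $p$ are $\sum_{\mathfrak a}B_r(e,g_{\mathfrak a}^{-1}e)$. As in Proposition 5.1,
$$\operatorname{Res}\Theta_m=\sum_{\varphi\in\mathcal G_m}\varphi(\gamma)\varphi(e)\operatorname{Res}f_\varphi=\pm\tfrac12\operatorname{Res}\Phi_m(1).$$
The last step uses $\int\operatorname{sgn}\,d\mu_\varphi=\pm2\varphi(e)$.

We have $\Theta_m=\sum_i\vartheta_i(\tau)\vartheta_i(m\tau)$, where the $\vartheta_i$ are the theta series of the cosets of $d\mathfrak a$ in $\mathfrak a$. Pass to a sublattice of index prime to $p$ with an orthogonal basis along $1$ and $\sqrt{-p}$. This writes $\vartheta_i$ as a sum of products $\vartheta'(\tau)\vartheta''(p\tau)$ of unary theta series, with $\vartheta',\vartheta''$ of level prime to $p$. Since $\vartheta''(p\tau)\equiv\vartheta''(\tau)^p$, each $\vartheta_i$ reduces to a holomorphic mod $p$ form of weight $(p+1)/2$ and tame level $d$.

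This weight is less than $p-1$, the weight of the Hasse invariant. So evaluation at supersingular points is injective on such forms. The tensor $\sum\vartheta_i\otimes\vartheta_i$ is nonzero modulo $p$, because its constant term is the class number of $k$, which is less than $p$. Hence $\sum\vartheta_i(E)\otimes\vartheta_i(E')\ne0$ for some supersingular $E,E'$ with level $d$ structures.

Choose $\theta:E\to E'$ respecting these structures, with degree a nonresidue modulo $p$. Lemma 6.1 gives an isogeny $E\to E'$ respecting them whose degree is a large prime $m_0$ inert in $k$. Then $\Theta_{m_0}$, viewed as a mod $p$ form of weight $p+1$, is nonzero at a supersingular point. Its differential is obtained by dividing by the Hasse invariant, which has simple zeros. So $\operatorname{Res}\Phi_{m_0}(1)$ has a unit entry.

Finally, $t\operatorname{sgn}(t)\equiv1\pmod{\mathfrak p}$ on $T$. So there is a continuous $f\equiv1\pmod{\mathfrak p}$ with $f(-t/\eta)=t\operatorname{sgn}(t)$. By (6), $\operatorname{Res}\Phi_{m_0}(f)\ne0$. Proposition 5.1 now gives the required $\varphi$. ∎

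## 7. Proofs of the theorems

**Proof of Theorem B.** Suppose that $X_{pm}/w_m$ has a non-CM rational point for infinitely many $m$. Apply Lemma 3.1, and pass to a subsequence on which $k$ and $d$ are constant.

Work in the coordinate $t$, and write $\eta_m,\kappa_m$ for the constants at level $m$. The points $z_m$ are defined over one finite extension $L$ of $k_p$. They lie in the compact set of $L$-points reducing to the midpoint of $e$. So we may assume that $z_m\to z\notin T$ and $\eta_m\to\eta$. Put $\kappa=\eta/\bar\eta$ and $m_\infty=-N\eta$.

*Step 1: a limiting integrand.* Put
$$Y_m(t)=t^n+(\kappa_m/t)^n,\qquad\xi_m=Y_m(z_m).$$
The map $Y_m$ is the quotient by the group generated by $j$ and the roots of unity in $R\cap k$. It satisfies $Y_m(wt)=-Y_m(t)$. Since $z_m$ is not CM, $\xi_m\neq0,\infty$.

Let $P=[z_m]$ and $h_m=(\xi_m-Y_m)/(\xi_m+Y_m)$. The divisor of $h_m$ maps to the rational divisor $n(1-w_p)(1+w_m)P$. By Lemma 3.2 and (7),
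$$\int_T\log h_m\,d\mu_\varphi=0\qquad(\varphi\in\mathcal G_m).\tag{8}$$

Let $Y=t^n+(\kappa/t)^n$ and $\xi=Y(z)=\lim\xi_m$. Then $\pm\xi\notin Y(T)$. For suitable constants $c_m$, the functions $c_m\log h_m$ converge uniformly on $T$ to
$$F=\begin{cases}\log\dfrac{\xi-Y}{\xi+Y}&\text{if }\xi\ne0,\infty\quad(c_m=1),\\[2mm] Y&\text{if }\xi=\infty\quad(c_m=-\xi_m/2),\\[1mm] 1/Y&\text{if }\xi=0\quad(c_m=-1/(2\xi_m)).\end{cases}$$
In each case $F(\kappa/t)=F(t)$.

Choose a continuous $f$ on $O_p^\times$ with $f(-t/\eta)=\operatorname{sgn}(t)F(t)$ for $t\in T$. Continuous functions on closed subsets of $O_p^\times$ extend with the same sup norm. So there are $f_m$ converging uniformly to $f$ with
$$f_m(-t/\eta_m)=\operatorname{sgn}(t)\,c_m\log h_m(t).$$
By (8) and Proposition 5.1, $\operatorname{Res}\Phi_m(f_m)=0$. By (6), $\|\operatorname{Res}\Phi_m(f)\|\to0$.

*Step 2: passage to a fixed level.* Take $m_0$ and $\mu=\mu_\varphi$ from Lemma 6.4. Write $\eta_0,\kappa_0$ for the constants at level $m_0$. Let $u\in T$ be arbitrary, and put $\lambda=\eta/(u\eta_0)$, so that $m_0N\lambda=m_\infty$.

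Every ray class of $k$ contains infinitely many primes of degree one. So there are elements $\lambda_i\in O$ of large prime norms $\ell_i$, with $\lambda_i\equiv1\pmod d$ and $\lambda_i\to\lambda$ in $O_p$. Proposition 6.2 gives $\|\operatorname{Res}\Phi_{m_0\ell_i}(f)\|\to0$. By Lemma 6.3 and (6),
$$\operatorname{Res}\Phi_{m_0}(f^\lambda)=0 .$$

Put $u'=\eta/(\bar\lambda\eta_0)$. Then $uu'=\kappa/\kappa_0$, so $\operatorname{sgn}u'=\operatorname{sgn}u$. Proposition 5.1 gives
$$\int_T\big(F(ut)+F(u't)\big)d\mu(t)=0.$$
Now $F(u't)=F(u\kappa_0/t)$, and $\mu$ is invariant under $t\mapsto\kappa_0/t$. So the two terms have equal integrals, and
$$\int_TF(ut)\,d\mu(t)=0\qquad\text{for every }u\in T.\tag{9}$$

*Step 3: the contradiction.* If $F=Y$, then (9) says that $u^n\int t^nd\mu+\kappa^nu^{-n}\int t^{-n}d\mu=0$ for all $u\in T$. This contradicts $\int t^nd\mu\ne0$.

In the other two cases, $F$ is locally analytic on $T$, and we differentiate (9) in $u$. This shows that (9) also holds for $G(t)=tF'(t)$. The function $G$ is rational and has no poles on $T$. It vanishes at $\infty$, and it vanishes to order exactly $n$ at $0$.

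Write $T=Z\times T_0$, with $Z$ finite and $T_0\simeq\mathbb Z_p$. Replace $G(t)$ by $\sum_{\zeta\in Z}\zeta^{-n}G(\zeta t)$. All the listed properties persist, and now $G(\zeta t)=\zeta^nG(t)$ for $\zeta\in Z$. Define a bounded measure $\mu'$ on $T_0$ by
$$\int_{T_0}g\,d\mu'=\int_T\zeta^ng(t_0)\,d\mu(\zeta t_0).$$
It is nonzero, because $\int t_0^n\,d\mu'=\int t^nd\mu$. By (9), it annihilates every $T_0$-translate of $G$.

Enlarge $L$ to contain the values of $\mu$. The bounded $L$-valued measures on $T_0$ form the algebra $\mathcal O_L[[S]]\otimes L$. By Weierstrass preparation, the ideal generated by $\mu'$ has finite codimension. This ideal annihilates all the functions $G(ut)$ with $u\in T_0$, so these span a finite-dimensional space. Since $T_0$ is infinite, the same holds for them as rational functions.

But $G$ is nonzero and vanishes at $0$ and $\infty$, so it has a pole in $\mathbb C_p^\times$. Its translates then have infinitely many distinct poles, and cannot span a finite-dimensional space. This contradiction proves Theorem B. ∎

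**Proof of Theorem A.** Let $(D,m)$ be premodular with $m\neq D$. By [BFGR, Thms 1.4(i) and 3.2], $D=pm$ with $p$ prime, and $X_D/w_m$ has a non-CM rational point. Proposition 2.1 gives $p\not\equiv1\pmod4$ and the explicit assertion about $p$. Propositions 2.1 and 4.1 bound $p$ by an absolute constant. For each remaining $p$, Theorem B leaves finitely many $m$. ∎
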